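\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\h}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title{A stable real blow-down in mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Braxton, Lee and Zhu showed that the M\"obius shrinker in $\R^4$ is linearly stable. We prove that it is nonlinearly stable in $\R^N$ for every $N\ge4$, under arbitrary perturbations of the flow. We also determine the flow after the singularity: it becomes smooth at once, with a self-expanding disk in place of the M\"obius band. As an application, the connected sum of $k$ projective planes has an open set of embeddings whose flows are unique, pass through exactly $k$ M\"obius singularities, and then shrink to a round point.
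\end{abstract}
\maketitle

\section{\bf Introduction}
\label{sec:intro}

A singularity of the mean curvature flow matters for generic initial data only if it survives perturbation. Colding--Minicozzi \cite{CM12} introduced $F$-stability as a linear test for this, and found that planes and spheres are the only embedded hypersurface shrinkers that pass it. In higher codimension there is another example. Braxton--Lee--Zhu \cite{BLZ} proved the $F$-stability of the \emph{M\"obius shrinker}
\begin{equation}\label{eq:M}
M=\left\{\left(e^{2i\theta}\cosh r,\ \sqrt2\,e^{-i\theta}\sinh r\right):\theta,r\in\R\right\}\subset\mathbb C^2,
\end{equation}
which was found by Lee--Wang \cite{LW09}. Lee--Lee \cite{LL26} then showed that the other members of the Lee--Wang family are $F$-unstable.

These results concern the second variation. It is asked in \cite{BLZ} whether $M$ occurs as a singularity of a closed surface, for instance a Klein bottle, whether the flow then loses an $\mathbb{RP}^2$ summand, and whether this behavior persists under perturbation. We answer all three questions affirmatively.

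Fix $N\ge4$ and regard $M$ as a surface in $\R^N$. By a \emph{flow} we mean a two-dimensional unit-regular integral Brakke flow in $\R^N$ with finite entropy; see Section~\ref{sec:prelim}. A spacetime point is a \emph{M\"obius singularity} if some tangent flow there equals $\sqrt{-t}\,QM$ for $t<0$, with multiplicity one, where $Q\in O(N)$. The asymptotic cone $\cC$ of $M$ is the Schoen--Wolfson $(2,1)$-cone. In Section~\ref{sec:after} we construct a self-expander $E$ which is asymptotic to $\cC$ and is a smooth graph over a plane. Put
\[
\cB_t=\sqrt{-t}\,M\quad(t<0),\qquad \cB_0=\cC,\qquad \cB_t=\sqrt t\,E\quad(t>0).
\]

\begin{thm}\label{thm:main}
Let $X=(x_0,t_0)$ be a M\"obius singularity of a flow $\mu$.
\begin{enumerate}
\item[(a)] There is a spacetime neighborhood $\mathcal U$ of $X$ with the following property. If flows $\mu^i$ with uniformly bounded entropy converge to $\mu$, then for large $i$ the flow $\mu^i$ has exactly one singular point $X_i$ in $\mathcal U$. It is a M\"obius singularity, and $X_i\to X$.
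\item[(b)] For some $Q\in O(N)$, the parabolic dilations of $\mu$ about $X$ converge to $Q\cB$, smoothly on compact subsets of $(\R^N\times\R)\setminus\{(0,0)\}$. In particular, $X$ is an isolated singular point. In a small ball about $x_0$, the flow is a M\"obius band just before time $t_0$ and a disk just after.
\end{enumerate}
\end{thm}

No symmetry or Lagrangian condition is imposed. In terms of initial data, it is enough to be close to $M$ on one large ball.

\begin{thm}\label{thm:initial}
For $\Lambda<\infty$ and $\eps\in(0,1/2)$ there is $\delta>0$ as follows. Let $\Sigma\subset\R^N$ be a closed embedded surface of entropy at most $\Lambda$ which agrees in $B_{1/\delta}$ with a normal graph over $M$ of $C^2$ norm at most $\delta$. Then every flow starting from $\Sigma$ has exactly one singular point in $B_{1/\eps}\times(0,1/\eps)$. It is a M\"obius singularity and lies within $\eps$ of $(0,1)$.
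\end{thm}

It follows that $M$ is a local minimizer of the entropy, and not only to second order (Corollary~\ref{cor:entropy}). The singularity can also be inserted, any number of times, into any smooth flow of closed surfaces.

\begin{thm}\label{thm:closed}
Let $S_t\subset\R^N$, $0\le t\le T$, be a smooth mean curvature flow of closed embedded surfaces, where $T>0$. Let $\mathcal V$ be a $C^\infty$ neighborhood of $S_T$, and let $k\ge1$. There is a nonempty $C^2$-open set of embedded surfaces $\Sigma\cong S_0\,\#\,k\,\mathbb{RP}^2$ with the following properties. The flow starting from $\Sigma$ is unique up to time $T$. It has exactly $k$ singular points in that time, all of them M\"obius singularities. At time $T$ it is a smooth surface in $\mathcal V$.
\end{thm}

With $S_0\cong\mathbb{RP}^2$ and $k=1$, this gives an open set of Klein bottles in $\R^4$ that turn into projective planes. With a round sphere it describes the whole flow.

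\begin{cor}\label{cor:round}
For every $k\ge1$, the connected sum of $k$ projective planes has a nonempty $C^2$-open set of embeddings in $\R^N$ whose flows are unique, pass through exactly $k$ M\"obius singularities, and then shrink to a round point. They have no other singularities.
\end{cor}

Several earlier results are close to ours. Uniqueness of asymptotically conical tangent flows is due to Chodosh--Schulze \cite{CS21} for hypersurfaces and to Lee--Zhao \cite{LZ-tangent} in all codimensions. Thus the new part of Theorem~\ref{thm:main}(b) concerns $t>t_0$. Closed hypersurface flows with a prescribed conical singularity were constructed in \cite{LZ-closed}; see also \cite{CLSZ}. Conical hypersurface shrinkers, however, are $F$-unstable. The flow of a hypersurface out of a conical singularity was analyzed by Chodosh--Daniels-Holgate--Schulze \cite{CDHS}, using the inner and outer flows available in codimension one.

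In Ricci flow, the counterpart of $M$ is the Feldman--Ilmanen--Knopf blow-down shrinker, whose linear stability is due to Naff--Ozuch \cite{NO25}. Its formation from open sets of metrics is the subject of recent work of Shin \cite{Shin} and of Kim--Ozuch \cite{KO26}. Theorems~\ref{thm:main}(a) and~\ref{thm:initial} are mean curvature flow analogues of the dynamical stability in \cite{KO26}.

The proof has two halves. Section~\ref{sec:before} treats the time before the singularity. We show that a flow near $\sqrt{-t}\,M$ is twice as near at a smaller scale, after a rotation and a spacetime translation. This is the iteration of Allard--Almgren \cite{AA81} for integrable cones, and its linear input is the theorem of \cite{BLZ}. We measure distance against a weight that grows faster than linearly, which makes closeness a local condition. The conical end is controlled by squared-distance barriers, an idea of Ambrosio--Soner \cite{AS96}.

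Section~\ref{sec:after} treats the time after the singularity. We show that every Brakke flow out of $\cC$ is supported in $\sqrt t\,E$. The integral of the squared vertical distance to $\sqrt t\,E$ is $O(t^2|\log t|)$ as $t\to0$, and it grows no faster than $t^{\beta^2/2}$, where $\beta$ bounds the Hessian of the graph $E$. An ODE estimate gives $\beta<2$, so the integral vanishes. Section~\ref{sec:final} combines the two halves and ends with some remarks.

\section{\bf Preliminaries}
\label{sec:prelim}

Surfaces are connected, smooth and properly embedded unless they are cones, and we identify a surface with its area measure. We write $x=(z,w)\in\R^{N-2}\times\mathbb C$, where $\R^{N-2}$ contains the first factor $\mathbb C$ in \eqref{eq:M}. Put
\[
\rho(x,t)=(|x|^2+|t|)^{1/2},\qquad
\Phi_{y,s}(x,t)=\frac{e^{-|x-y|^2/4(s-t)}}{4\pi(s-t)},\qquad
\square f=\partial_tf-\min_P\tr_P\nabla^2f,
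\]
where $P$ ranges over all $2$-planes. The operator $\square$ is sublinear. The entropy $\lambda$ of a measure is the supremum of the integrals of the functions $\Phi_{y,s}(\cdot,0)$, $s>0$. A bound on it is equivalent to a bound on area ratios. Since $M$ is a shrinker, $\lambda(M)=\int_M\Phi_{0,1}(\cdot,0)$.

\subsection{Brakke flows}
Our flows $\mu=(\mu_t)$ are defined on time intervals that are unbounded above. A point later than the initial time is \emph{regular} if, in a full spacetime neighborhood, the flow is empty or is a smooth embedded flow of multiplicity one. Otherwise it is \emph{singular}. \emph{Unit-regular} means that all points of Gaussian density one are regular. A flow \emph{starts from} $\Sigma$ if $\mu_0=\Sigma$ and $\mu_t\to\mu_0$ as $t\downarrow0$. For $Q\in O(N)$, $Y=(y,s)$ and $r>0$, let $\mu^{Q,Y,r}$ be the flow obtained from $\mu$ by the change of variables
\[
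(x,t)\mapsto\left(r^{-1}Q^{-1}(x-y),\ r^{-2}(t-s)\right).
\]

We use the following standard facts.
\begin{enumerate}
\item[(F1)] For a compactly supported $C^2$ function $\phi\ge0$, Brakke's inequality gives
\[
\int\phi\,d\mu_b-\int\phi\,d\mu_a\le\int_a^b\!\!\int\square\phi\,d\mu_t\,dt.
\]
The same holds with $\Phi_{y,s}\,d\mu_t$ in place of $d\mu_t$ if $s>b$, and then $\phi$ and its derivatives may have polynomial growth. This is the weighted monotonicity formula \cite{Hu90,Il94,Ec04}.
\item[(F2)] A sequence of flows with bounded entropy has a subsequence converging to a flow, as measures at every time. Near a regular point of the limit, the flows are eventually regular and converge smoothly \cite{Il94,Wh05}, \cite[Theorem 4.2]{SW20}.
\item[(F3)] There are $\eta,C>0$ as follows. If all Gaussian density ratios of scale at most $r$, centered in a parabolic ball of radius $r$, are below $1+\eta$, then the center of the ball is regular and $|A|\le C/r$ there \cite{Wh05,SW20}.
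\item[(F4)] Every closed surface has a flow starting from it. It is obtained by elliptic regularization with mod $2$ coefficients \cite{Il94,Wh09,SW20}.
\end{enumerate}

\begin{lemma}\label{lem:constancy}
Let $\Gamma_t$, $a<t<b$, be a smooth mean curvature flow of surfaces with $\spt\mu_t\subset\Gamma_t$. Then $\mu_t=m(t)\Gamma_t$ for almost every $t$, with $m$ integer-valued and nonincreasing. If $m=1$ on an interval $(a',a'')$, then $\mu_t=\Gamma_t$ for all $t\in(a',b)$.
\end{lemma}

\begin{proof}
For almost every $t$, the first variation of $\mu_t$ is given by a mean curvature vector normal to $\Gamma_t$. Testing with tangential fields shows that the multiplicity is constant. By (F1) it cannot jump upwards. On an open interval where $m=1$, (F1) gives $\mu_t=\Gamma_t$ at every time. If such an interval ends at $t_1<b$, then the points of $\Gamma_{t_1}\times\{t_1\}$ have density one. They are regular, so the interval can be extended.
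\end{proof}

\subsection{Barriers}

\begin{lemma}\label{lem:max}
Let $f$ be smooth on an open subset $\Omega$ of spacetime, and let
\[
Z=\{(x,t)\in\Omega: a\le t\le b,\ x\in\spt\mu_t,\ f(x,t)>0\}.
\]
Suppose that $Z$ has compact closure in $\Omega$ and contains no point with $t=a$, and that $\square f\le Cf$ on $Z$. Then $Z$ is empty.
\end{lemma}

\begin{proof}
Let $\phi=\zeta\max(f,0)^3$, where $\zeta$ is a cutoff in $\Omega$ equal to $1$ near $\overline Z$. Then $\square\phi\le3C\phi$ on $\spt\mu_t$. Apply (F1) and Gronwall's inequality.
\end{proof}

Taking $f=R^2-|x-y|^2-4t$ gives the usual comparison with spheres:
\begin{equation}\label{eq:sphere}
|x-y|^2\ge\dist(y,\spt\mu_0)^2-4t\qquad\text{for }t\ge0,\ x\in\spt\mu_t,\ y\in\R^N.
\end{equation}

A \emph{defining map} for a smooth mean curvature flow $\Gamma_t$ is a smooth vector-valued map $g(x,t)$ such that $g(\cdot,t)$ vanishes exactly on $\Gamma_t$, and its spatial differential $dg$ has kernel $T\Gamma_t$ there. An example is $g=(\chi\cdot(x-\pi),1-\chi)$, where $\pi$ is the nearest point projection and $\chi$ is a cutoff equal to $1$ near $\Gamma_t$. The next lemma is a flexible form of the distance estimate in \cite{AS96}.

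\begin{lemma}\label{lem:defining}
If $g$ is a defining map, then on each compact set $\square|g|^2\le C|g|^2$ for some $C$.
\end{lemma}

\begin{proof}
For any plane $P$,
\begin{equation}\label{eq:g2}
(\partial_t-\tr_P\nabla^2)|g|^2=-2\big|dg|_P\big|^2+2\langle g,\partial_tg-\tr_P\nabla^2g\rangle.
\end{equation}
We need only consider $x$ near $\Gamma_t$. Let $y$ be the nearest point of $\Gamma_t$ and $T=T_y\Gamma_t$. Differentiating $g=0$ along the flow gives $\partial_tg-\tr_T\nabla^2g=0$ at $y$. Also $|x-y|\le C|g(x,t)|$, and the orthogonal projections satisfy $\|\Pi_P-\Pi_T\|\le C\big|dg_y|_P\big|$. Hence at $x$,
\[
|\partial_tg-\tr_P\nabla^2g|\le C\left(|g|+\big|dg|_P\big|\right).
\]
Insert this in \eqref{eq:g2} and use Young's inequality.
\end{proof}

Together with \eqref{eq:sphere}, these three lemmas give weak-strong uniqueness.

\begin{cor}\label{cor:weak-strong}
Let $S_t$ be a smooth mean curvature flow of closed surfaces. If $\spt\mu_0\subset S_0$, then $\spt\mu_t\subset S_t$. If $\mu$ starts from $S_0$, then $\mu_t=S_t$.
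\end{cor}

\subsection{Spectrum of the M\"obius shrinker}
The linearization of the rescaled flow at $M$ is $\partial_\tau V=LV$, where
\[
LV=\Delta^\perp V-\tfrac12\nabla^\perp_{x^T}V+\langle A_{ij},V\rangle A_{ij}+\tfrac12V
\]
acts on normal fields. It is self-adjoint in $L^2(e^{-|x|^2/4})$. Let $\mathcal L=\Delta-\frac12\nabla_{x^T}$ on functions. The identity $\mathcal L|x|^2=4-|x|^2$ gives $\||x|V\|_{L^2}\le C\|V\|_{H^1}$ in the weighted norms. As $A$ is bounded, $L$ has discrete spectrum. For $N=4$, the following is Theorem~1.1 of \cite{BLZ} together with the corollary in Section~7.2 there.

\begin{prop}\label{prop:spectrum}
The nonpositive eigenvalues of $-L$ are $-1$, $-\frac12$ and $0$. The eigenspaces consist, respectively, of the multiples of $\h$, the fields $y^\perp$ with $y\in\R^N$, and the fields $(\Xi x)^\perp$ with $\Xi\in\mathfrak{so}(N)$.
\end{prop}

\begin{proof}[Proof for $N>4$]
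In the additional normal directions $L=\mathcal L+\frac12$. So we need the eigenfunctions of $-\mathcal L$ with eigenvalue at most $\frac12$ to be the constants and the linear functions. This is also noted in \cite{BLZ}, and can be checked directly. We have
\[
\mathcal Lf=(3\cosh^2r-1)^{-1}\left(f_{rr}-\tfrac34\sinh(2r)f_r+\tfrac12f_{\theta\theta}\right),
\]
and the coefficient of $e^{in\theta}$ in a function on $M$ has the parity of $n$. For $n=0$, the functions $1$ and $\cosh(2r)-3$ have eigenvalues $0$ and $1$. By Sturm's theorem they are the first two even eigenfunctions. For $|n|=1$ and $|n|=2$, the functions $\sinh r$ and $\cosh r$ have eigenvalue $\frac12$, and they are the first of their parity. Increasing $|n|$ by $2$ strictly increases the Rayleigh quotient.
\end{proof}

Let $\gamma$ be the least positive eigenvalue of $-L$. We fix $\alpha=\min(2\gamma,1)$.

\section{\bf Before the singular time}
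\label{sec:before}

In this section all flows have entropy at most $\Lambda$, and constants may depend on $N$ and $\Lambda$. Write $M_t=\cB_t$ and $d(x,t)=\dist(x,M_t)$ for $t\le0$. Note that $d\le2\rho$.

\subsection{Estimates on the conical end}

\begin{lemma}\label{lem:barrier}
There are $K\ge1$ and $C$ as follows. Suppose $d\le\eps\rho^{1+\alpha}$ on $\spt\mu_{-1}$, and let $-1<b<0$.
\begin{enumerate}
\item[(a)] For $-1\le t\le b$ we have $d\le C_b\,\eps\rho^{1+\alpha}$ on $\spt\mu_t$, with $C_b$ depending on $b$.
\item[(b)] Suppose also that $d\le\eps\rho^{1+\alpha}$ on $\spt\mu_t\cap\{|x|\le2K\sqrt{-t}\}$ for $-1\le t\le b$. Then (a) holds with $C$ in place of $C_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Where $w\ne0$, the surface $M_t$ is the graph
\begin{equation}\label{eq:M-graph}
z=\sqrt{\tfrac12|w|^2-t}\ \frac{\bar w^2}{|w|^2}.
\end{equation}
So $M_t$ is a smooth flow on $\{t\le0\}\setminus\{(0,0)\}$. It has a defining map $g=(\chi\cdot(x-\pi),(1-\chi)\rho)$, where $\chi$ is a cutoff function of $d^2/\rho^2$. The function $W=|g|^2$ is parabolically homogeneous of degree two. Lemma~\ref{lem:defining} on $\{\rho=1,\ t\le0\}$ and scaling give
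\[
C_0^{-1}d^2\le W\le C_0d^2,\qquad\square W\le C_0\rho^{-2}W.
\]
We apply Lemma~\ref{lem:max} to $f=W-8C_0\eps^2\psi$ for two choices of $\psi$. Both grow like $|x|^{2+2\alpha}$, so $f<0$ for large $|x|$.

For (a), take $\psi=e^{D(t+1)}(1+|x|^2)^{1+\alpha}$. Then $f\le0$ on $\spt\mu_{-1}$. If $D$ is large in terms of $b$, then $\square f\le C_0|b|^{-1}f$ for $t\le b$.

For (b), take $\psi=|x|^{2+2\alpha}+Dt|x|^{2\alpha}$ on $\Omega=\{t<0,\ |x|>K\sqrt{-t}\}$, where $K^2=2D\ge1$. On $\Omega$ we have $\frac18\rho^{2+2\alpha}\le\psi\le|x|^{2+2\alpha}$ and $|\tr_P\nabla^2\psi|\le C_1|x|^{2\alpha}$, with $C_1$ independent of $D$. Choose $D\ge C_0+C_1$. Then $\square(-\psi)\le-C_0\rho^{-2}\psi$, so $\square f\le C_0\rho^{-2}f$. By hypothesis, $f\le0$ at the points of the support in $\Omega$ where $t=-1$ or $|x|\le2K\sqrt{-t}$. Hence $f\le0$ on the support in $\Omega$ for $-1\le t\le b$.
\end{proof}

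\begin{definition}
A flow is {\bf $\eps$-close} if it is defined for $t\ge-2$ and, for all $t\in[-2,-1]$,
\[
d\le\eps\rho^{1+\alpha}\ \text{ on }\spt\mu_t
\qquad\text{and}\qquad
\tfrac12\lambda(M)\le\int\Phi_{0,0}\,d\mu_t\le\tfrac32\lambda(M).
\]
\end{definition}

\begin{lemma}\label{lem:close}
If $\mu^i$ is $\eps_i$-close and $\eps_i\to0$, then $\mu^i_t\to M_t$ smoothly on compact subsets of $\R^N\times(-2,0)$. Conversely, if $\mu_t^i\to M_t$ for $-3<t<0$, then for large $i$ the flow $\mu^i$ is $\eps_i$-close, with $\eps_i\to0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:barrier}(a), any subsequential limit is supported in $M_t$. The entropy bound makes the Gaussian integrals converge, so its multiplicity is one on $(-2,-1)$. Apply Lemma~\ref{lem:constancy} and (F2). For the converse, use (F2) in a ball $B_R$. Outside $B_R$ we have $d\le2R^{-\alpha}\rho^{1+\alpha}$ at every point.
\end{proof}

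Since $M$ has bounded mean curvature, $d$ is Lipschitz on $\{t\le b/2\}$ for each $b<0$. Thus, for $-1\le t\le b$ and $|s|\le|b|/2$,
\begin{equation}\label{eq:move}
|d(Qx+y,t+s)-d(x,t)|\le C_b\left(|Q-I|+|y|+|s|\right)\rho^{1+\alpha}.
\end{equation}

\subsection{Decay}

\begin{lemma}\label{lem:decay}
There are $\ell\in(0,\frac12)$, $\eps_0>0$ and $C$ as follows. If $\mu$ is $\eps$-close and $0<\eps\le\eps_0$, then $\mu^{Q,Y,\ell}$ is $\frac\eps2$-close for some $Q$ and $Y$ with $|Q-I|+|Y|\le C\eps$.
\end{lemma}

\begin{proof}
Let $\mu^i$ be $\eps_i$-close with $\eps_i\to0$. It suffices to prove the conclusion along a subsequence, with $\ell$ and $C$ independent of the sequence.

By Lemma~\ref{lem:close}, on compact subsets of $\R^N\times(-2,0)$ the flow $\mu^i$ is the normal graph over $M_t$ of a field $v_i$ that tends to zero smoothly. Hence $v_i$ solves a linear parabolic system whose coefficients converge to those of the linearized flow. By Lemma~\ref{lem:barrier}(a) and interior estimates, a subsequence of $v_i/\eps_i$ converges smoothly to a solution $v$ of the linearized flow. Put
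\[
V(\xi,\tau)=(-t)^{-1/2}v(\sqrt{-t}\,\xi,t),\qquad\tau=-\log(-t),\quad\xi\in M.
\]
Then $\partial_\tau V=LV$ and $|V|\le C(\tau)(1+|\xi|)^{1+\alpha}$, where $C(\tau)$ is locally bounded and independent of the sequence.

Pair this equation with $\zeta_R\phi$, where $\phi$ is an eigenfield of $L$ and $\zeta_R$ is a standard cutoff at radius $R$. The terms $\nabla\zeta_R$ and $\mathcal L\zeta_R$ are uniformly bounded and vanish on $B_R$, so the errors disappear as $R\to\infty$. Thus $V(\tau)=e^{(\tau-\tau_0)L}V(\tau_0)$ for $\tau\ge\tau_0:=-\log\frac32$. By Proposition~\ref{prop:spectrum},
\[
V=ae^\tau\h+e^{\tau/2}y^\perp+(\Xi\xi)^\perp+V_1,\qquad|a|+|y|+|\Xi|\le C,\qquad\|V_1(\tau)\|_{L^2}\le Ce^{-\gamma\tau}.
\]
Interior estimates give $|V_1|\le Ce^{-\gamma\tau}$ for $|\xi|\le3K$ and $\tau\ge0$. Since $\alpha\le2\gamma$, in the original variables
\begin{equation}\label{eq:v1}
\left|v-a\h_{M_t}-y^\perp-(\Xi x)^\perp\right|\le C\rho^{1+\alpha}\qquad\text{for }|x|\le3K\sqrt{-t},\ -1\le t<0.
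\end{equation}

Let $Q_i=e^{\eps_i\Xi}$, $Y_i=\eps_i(y,-a)$ and $\tilde\mu^i=(\mu^i)^{Q_i,Y_i,1}$. The graph field of $\tilde\mu^i$, divided by $\eps_i$, converges on compact sets to the field on the left of \eqref{eq:v1}. So for any fixed $\ell$ and all large $i$,
\[
d\le C\eps_i\rho^{1+\alpha}\quad\text{on }\spt\tilde\mu^i_t\cap\{|x|\le2K\sqrt{-t}\},\qquad-1\le t\le-\ell^2,
\]
with $C$ independent of $\ell$. The same bound holds on all of $\spt\tilde\mu^i_{-1}$, by Lemma~\ref{lem:barrier}(a) and \eqref{eq:move} with $b=-\frac12$. Lemma~\ref{lem:barrier}(b) now gives $d\le C_2\eps_i\rho^{1+\alpha}$ on all of $\spt\tilde\mu^i_t$ for $-1\le t\le-\ell^2$, with $C_2$ independent of $\ell$.

After dilation by $\ell^{-1}$ this reads $d\le C_2\ell^\alpha\eps_i\rho^{1+\alpha}$. Fix $\ell$ with $C_2\ell^\alpha\le\frac12$. The bounds on the Gaussian integral hold for large $i$ because $\tilde\mu^i_t\to M_t$.
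\end{proof}

\begin{prop}\label{prop:trap}
There are $\eps_1,\nu>0$ and $C$ as follows. If $\mu$ is $\eps$-close and $0<\eps\le\eps_1$, then there are $Q$ and $X$ with $|Q-I|+|X|\le C\eps$ such that $\mu^{Q,X,r}$ is $C\eps r^\nu$-close for all $r\in(0,\frac12]$. In particular, $X$ is a M\"obius singularity.
\end{prop}

\begin{proof}
Iterating Lemma~\ref{lem:decay} gives $Q_j$ and $X_j=(x_j,t_j)$, starting from $I$ and $(0,0)$, such that $\mu^{Q_j,X_j,\ell^j}$ is $2^{-j}\eps$-close and
\[
|Q_{j+1}-Q_j|+\ell^{-j}|x_{j+1}-x_j|+\ell^{-2j}|t_{j+1}-t_j|\le C2^{-j}\eps.
\]
Let $Q$ and $X$ be the limits. Then $\mu^{Q,X,\ell^j}$ differs from $\mu^{Q_j,X_j,\ell^j}$ by a rotation and a spacetime translation of size $C2^{-j}\eps$. By Lemma~\ref{lem:barrier}(a) and \eqref{eq:move}, its support satisfies $d\le C2^{-j}\eps\rho^{1+\alpha}$ for $-1\le t\le-\ell^2/4$. If $\eps_1$ is small, Lemma~\ref{lem:close} gives the bounds on the Gaussian integral at these times. This proves the claim for $r\in[\ell^{j+1}/2,\ell^j/2]$, with $\nu$ defined by $\ell^\nu=\frac12$. The last statement follows from Lemma~\ref{lem:close}.
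\end{proof}

\section{\bf After the singular time}
\label{sec:after}

For $0\le\sigma\le1/\sqrt2$, let $\cC_\sigma$ be the cone $z=\sigma\bar w^2/|w|$. By \eqref{eq:M-graph}, $\cC=\cC_{1/\sqrt2}$. The smaller values of $\sigma$ will be needed for Theorem~\ref{thm:closed}. For a symmetric matrix, let $\|\cdot\|_1$ be the sum of the absolute values of the eigenvalues. For a vector-valued map $u$, put
\[
[\nabla^2u]=\max_{|e|=1}\big\|\nabla^2\langle e,u\rangle\big\|_1.
\]

\subsection{The expanding disk}

\begin{prop}\label{prop:expander}
For each $\sigma\in[0,1/\sqrt2]$ there is a smooth map $u\colon\mathbb C\to\mathbb C$ with bounded gradient whose graph $E_\sigma=\{z=u(w)\}$ is a self-expander. It satisfies $\sqrt t\,E_\sigma\to\cC_\sigma$ as measures when $t\downarrow0$, and
\begin{equation}\label{eq:expander-bounds}
\left|u(w)-\sigma\frac{\bar w^2}{|w|}\right|\le\frac C{1+|w|},\qquad\beta:=\sup\,[\nabla^2u]<2.
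\end{equation}
\end{prop}

We set $E=E_{1/\sqrt2}$.

\begin{proof}
For $\sigma=0$ take $u=0$. Otherwise we look for $u(re^{i\theta})=f(r)e^{-2i\theta}$. The graphical flow equation $\partial_tU=g^{ij}U_{ij}$ for $U=\sqrt t\,u(w/\sqrt t)$ becomes
\begin{equation}\label{eq:ode-f}
\frac{f''}{1+f'^2}+\frac{rf'-4f}{r^2+4f^2}=\frac{f-rf'}2.
\end{equation}
Put $h=f/r$ and $p=rf'/f$, and let a dot denote $r\frac d{dr}$. Then $f'=ph$ and $rf''=(\dot p+p^2-p)h$, so \eqref{eq:ode-f} is equivalent to
\begin{equation}\label{eq:ode}
\dot h=(p-1)h,\qquad\dot p=(4-p^2)R-\frac{r^2}2(p-1)(1+p^2h^2),\qquad R:=\frac{1+ph^2}{1+4h^2}.
\end{equation}

\emph{Step 1: solutions that are smooth at the origin.}
In the variables $(s,j,p)=(r^2,h^2,p)$ the system is autonomous. It has an equilibrium $(0,0,2)$ with eigenvalues $2,2,-4$. The unstable manifold is smooth and contains the invariant line $\{s=0,\ p=2\}$. It is therefore a graph $p=2-sG(s,j)$ with $G$ smooth, and the linearization gives $G(0,0)=\frac1{12}$. For $c>0$, solve
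\[
\varphi'(s)=-\tfrac12G(s,s\varphi^2)\varphi,\qquad\varphi(0)=c.
\]
Then $f=r^2\varphi(r^2)$ solves \eqref{eq:ode-f} near $0$ and depends continuously on $c$, and $u=\varphi(|w|^2)\bar w^2$ is smooth.

For $r>0$ we have $\dot p>0$ when $p=1$ and $\dot p<0$ when $p=2$. Hence $1<p<2$, the function $h$ is increasing, and $h\le cr$. So the solution exists for all $r$. Moreover $\dot p<0$ everywhere. This holds for small $r$. The right side of the equation for $\dot p$ has negative partial derivatives in $r$ and $h$, so at a first zero of $\dot p$ we would have $\ddot p<0$, which is impossible.

\emph{Step 2: the slope at infinity.}
Let $\sigma(c)=\lim_{r\to\infty}h$. Define $\kappa(r)>0$ by
\[
p-1=\frac1{1+\kappa r^2}.
\]
Then $\kappa\to\frac1{12}$ as $r\to0$, and \eqref{eq:ode} gives
\begin{equation}\label{eq:kappa}
(p-1)\dot\kappa=\tfrac12(1+p^2h^2)-\kappa\big((2+p)R+2(p-1)\big).
\end{equation}
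Since $R\le1$, the coefficient of $-\kappa$ is less than $6$. So $\dot\kappa>0$ wherever $\kappa\le\frac1{12}$, and it follows that $\kappa\ge\frac1{12}$ everywhere. Integrating the equation for $h$ gives
\begin{equation}\label{eq:slope}
\sigma(c)\le\sqrt{12}\,c,\qquad0\le\log\frac{\sigma(c)}{h(r)}\le\frac6{r^2}.
\end{equation}
In particular, $\sigma(c)$ is continuous and tends to $0$ with $c$.

Suppose that $\sigma(c)\le1/\sqrt2$. Then $h^2\le\frac12$, and so $R\ge(2+p)/6$. Where $\kappa=\frac12$, equation \eqref{eq:kappa} gives
\[
2(p-1)\dot\kappa\le1+\frac{p^2}2-\frac{(2+p)^2}6-2(p-1)=\frac{(p-1)(p-7)}3<0.
\]
Hence $\kappa<\frac12$ everywhere. Thus $h\sqrt{1+r^2/2}\,/\,r$ is strictly increasing, and $\sigma(c)>\sqrt2\,c$. We have shown that
\[
\sigma(c)\le1/\sqrt2\quad\Longrightarrow\quad c<\tfrac12.
\]
So $\sigma(\frac12)>1/\sqrt2$, and every $\sigma\in(0,1/\sqrt2]$ equals $\sigma(c)$ for some $c<\frac12$. Fix such a $c$. The first estimate in \eqref{eq:expander-bounds} follows from \eqref{eq:slope}. The singular values $ph$ and $2h$ of $\nabla u$ are bounded and tend to $\sigma$ and $2\sigma$. This gives the convergence of measures.

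\emph{Step 3: the Hessian.}
In the orthonormal polar frame,
\[
\nabla^2u=e^{-2i\theta}\begin{pmatrix}f''&-2ih'\\-2ih'&-q\end{pmatrix},\qquad q:=(4-p)\frac hr>0.
\]
A real symmetric $2\times2$ matrix satisfies $\|S\|_1=\max\big(|\tr S|,\sqrt{(S_{11}-S_{22})^2+4S_{12}^2}\big)$. Therefore
\[
[\nabla^2u]\le\max\left(4h',\ q+f'',\ q-f''\right).
\]
By Step 1,
\[
4h'=4(p-1)\frac hr\le4c,\qquad q+f''=\big(4-p(2-p)+\dot p\big)\frac hr\le4c.
\]
For the third quantity, \eqref{eq:ode-f} gives
\[
q-f''=\frac{(4-p^2)h^2}{1+4h^2}\,q+\frac12(1+p^2h^2)\,r(p-1)h.
\]
Here $q\le3c\le\frac32$ and $h^2/(1+4h^2)\le\frac16$. Since $\kappa\ge\frac1{12}$, we also have $r(p-1)\le\sqrt3$, so $r(p-1)h\le\sqrt{3/2}<\frac54$. Thus
\[
q-f''\le\frac{4-p^2}4+\frac58\left(1+\frac{p^2}2\right)=\frac{13}8+\frac{p^2}{16}\le\frac{15}8.
\]
We conclude that $\beta\le\max(4c,\frac{15}8)<2$.
\end{proof}

\subsection{Flows out of the cone}
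For graphs, Lemma~\ref{lem:defining} holds with an explicit constant and at any distance from the graph.

\begin{lemma}\label{lem:graph}
If the graphs $z=U(w,t)$ move by mean curvature and $g=z-U(w,t)$, then
\[
\square|g|^2\le\tfrac12[\nabla^2U]^2|g|^2.
\]
\end{lemma}

\begin{proof}
Regard $U$ as a function on $\R^N$ that is independent of $z$, and let $T=\ker dg$. The flow equation is $\partial_tU=\tr_T\nabla^2U$. Given $P$, let $a$ be the operator norm of $\Pi_P-\Pi_T$. As $P$ and $T$ have the same dimension, $a$ is the maximum of $|\Pi_{T^\perp}v|$ over unit vectors $v\in P$. Since $dg\,(dg)^T\ge I$, it follows that $\big|dg|_P\big|\ge a$. Also
\[
|\partial_tg-\tr_P\nabla^2g|=\left|\tr\big((\Pi_P-\Pi_T)\nabla^2U\big)\right|\le a[\nabla^2U].
\]
So \eqref{eq:g2} is at most $-2a^2+2a[\nabla^2U]|g|$. Maximize over $a$.
\end{proof}

\begin{prop}\label{prop:cone}
Let $0\le\sigma\le1/\sqrt2$. If $\mu$ is an integral Brakke flow of finite entropy with $\spt\mu_0\subset\cC_\sigma$, then $\spt\mu_t\subset\sqrt t\,E_\sigma$ for all $t>0$.
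\end{prop}

\begin{proof}
Let $x\in\spt\mu_t$ and $\delta=\dist(x,\cC_\sigma)$. Taking $y=x$ in \eqref{eq:sphere} gives $\delta\le2\sqrt t$. We improve this when $|x|/\sqrt t$ is large. The cone has a smooth embedded link. So for a fixed small $c>0$, the normal segment from the cone to $x$ extends to a point $y$ with $\dist(y,\cC_\sigma)=c|x|$ and $|x-y|=c|x|-\delta$. Then \eqref{eq:sphere} gives $\delta\le4t/(c|x|)$. In all cases, $\delta\le Ct/\rho$.

Let $g=z-\sqrt t\,u(w/\sqrt t)$. The cone is a Lipschitz graph, so $\rho\le C(|w|+\sqrt t)$ on $\spt\mu_t$, and \eqref{eq:expander-bounds} gives $|g|\le Ct/\rho$ there. Fix $s>0$ and put $I(t)=\int|g|^2\Phi_{0,s}\,d\mu_t$. The bound on area ratios gives
\[
I(t)\le Ct^2|\log t|\qquad\text{for small }t.
\]
On the other hand, $\square|g|^2\le\frac{\beta^2}{2t}|g|^2$ by Lemma~\ref{lem:graph}. By (F1) and Gronwall's inequality,
\[
I(t_2)\le(t_2/t_1)^{\beta^2/2}I(t_1)\qquad\text{for }0<t_1<t_2<s.
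\]
Since $\beta^2/2<2$, letting $t_1\to0$ shows that $I(t_2)=0$.
\end{proof}

\begin{cor}\label{cor:eternal}
If a flow equals $M_t$ on an interval $(a,0)$, then it equals $\cB_t$ for all $t>a$. The origin is its only singular point with $t>a$.
\end{cor}

\begin{proof}
The points of $(\cC\setminus\{0\})\times\{0\}$ have density one, so they are regular. With (F1), this gives $\mu_0=\cC$ and $\mu_t\ne0$ for small $t>0$. By Proposition~\ref{prop:cone} and Lemma~\ref{lem:constancy}, $\mu_t=m(t)\sqrt t\,E$ for almost every $t>0$. Since $\sqrt t\,E\to\cC$, (F1) forces $m\le1$. So $m=1$ for small $t$, and Lemma~\ref{lem:constancy} applies.
\end{proof}

\section{\bf Stability of the M\"obius singularity}
\label{sec:final}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By Lemma~\ref{lem:close}, there are $Q'$ and $r_i\to0$ such that $\mu^{Q',X,r_i}$ is $\eps_i$-close with $\eps_i\to0$. We first record a consequence of Sections~\ref{sec:before} and~\ref{sec:after}.

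\emph{Claim.} Let $\hat\mu^i$ be $\eps_i$-close with $\eps_i\to0$ and bounded entropy. Let $\hat Q_i$ and $\hat X_i$ be given by Proposition~\ref{prop:trap}. If $Y_i\to(0,0)$ are singular points of $\hat\mu^i$, then $Y_i=\hat X_i$ for large $i$.

Otherwise $s_i=\rho(Y_i-\hat X_i)$ is positive along a subsequence, and it tends to $0$. For every fixed $R$, the flows $(\hat\mu^i)^{\hat Q_i,\hat X_i,Rs_i}$ are $o(1)$-close. So every subsequential limit of $(\hat\mu^i)^{\hat Q_i,\hat X_i,s_i}$ equals $M_t$ for all $t<0$. By Corollary~\ref{cor:eternal}, it is regular on $\{\rho=1\}$. Each of these flows has a singular point on $\{\rho=1\}$, which contradicts (F2). This proves the claim.

Apply the claim to $\hat\mu^i=\mu^{Q',X,r_i}$ and $Y_i=(0,0)$, and fix a large $i$. The point given by Proposition~\ref{prop:trap} is then $X$ itself. Thus, for some $Q$, the flow $\mu^{Q,X,r}$ is $O(r^\nu)$-close as $r\to0$. By Lemma~\ref{lem:close} and Corollary~\ref{cor:eternal}, every subsequential limit is $\cB$. By (F2), the convergence is smooth away from the origin.

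For the topology, take $X=(0,0)$. The surface $\cB_t$ is transverse to all spheres about $0$ of radius at least $2\sqrt{|t|}$. By the smooth convergence, so is $\mu_t$ near $X$. Hence, for small $r$ and $0<|t|\ll r^2$, the part of $\mu_t$ in $\overline B_r$ is its part in $\overline B_{2\sqrt{|t|}}$ with a collar attached. The latter part is diffeomorphic to the M\"obius band $M\cap\overline B_2$ if $t<0$, and to the disk $E\cap\overline B_2$ if $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By (b), we can choose a bounded neighborhood $\mathcal U$ of $X$ such that all other points of its closure are regular for $\mu$. By (F2), the singular points of $\mu^i$ in $\mathcal U$ tend uniformly to $X$. Choose $r_i\to0$ so slowly that they lie within parabolic distance $o(r_i)$ of $X$, and that $\hat\mu^i=(\mu^i)^{Q,X,r_i}$ converges to $M_t$ for $t<0$. This is possible by (b) and (F2). By Lemma~\ref{lem:close}, $\hat\mu^i$ is $o(1)$-close. Proposition~\ref{prop:trap} gives a M\"obius singularity $X_i\to X$ of $\mu^i$. By the claim above, for large $i$ there is no other singular point in $\mathcal U$.
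\end{proof}

\subsection{Uniqueness through the singularity}

\begin{prop}\label{prop:unique}
Let $\mu$ and $\mu'$ start from the same closed surface and agree for $t<t_0$, where $t_0>0$. If every singular point of $\mu$ at time $t_0$ is a M\"obius singularity, then they agree up to some time later than $t_0$.
\end{prop}

\begin{proof}
Translate time so that $t_0=0$. Gaussian densities and M\"obius singularities are determined by the past. So by Theorem~\ref{thm:main}(b), the two flows have the same finite singular set at time $0$, and they are otherwise regular for $0\le t\le\tau$ if $\tau$ is small. In particular $\mu_0=\mu'_0$. The supports are bounded, by \eqref{eq:sphere}.

Consider one singular point, and use the coordinates of Theorem~\ref{thm:main}(b). By Corollary~\ref{cor:eternal}, the same coordinates serve for both flows. Apply the smooth convergence at the scale $|w|+\sqrt t$. It shows that, near this point and for $t\ge0$, the flows are graphs $z=U(w,t)$ and $z=U'(w,t)$ with
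\[
|\partial_tU|+|\partial_tU'|\le\frac C{|w|+\sqrt t},\qquad\sqrt t\,[\nabla^2U]\le\beta'<2.
\]
Since $U=U'$ at $t=0$, integration gives $|U-U'|\le Ct/(|w|+\sqrt t)$.

Let $\chi$ be a spatial cutoff which equals $1$ near the singular points and is supported in these neighborhoods, after decreasing $\tau$. Let $g_0$ be a defining map for $\mu$ away from the singular points, and put $g=(\chi\cdot(z-U),(1-\chi)g_0)$. We use Lemma~\ref{lem:graph} near the singular points and Lemma~\ref{lem:defining} elsewhere. On bounded sets this gives
\[
\square|g|^2\le\left(\frac{\beta'^2}{2t}+C\right)|g|^2\qquad\text{for }0<t\le\tau.
\]
On $\spt\mu_t'$ we have $|g|\le Ct$ away from the singular points. With the bound on $U-U'$, this gives $\int|g|^2d\mu'_t\le Ct^2|\log t|$. As in Proposition~\ref{prop:cone}, the integral vanishes. So $\spt\mu'_t\subset\spt\mu_t$ for small $t>0$, and by symmetry the flows agree.
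\end{proof}

\subsection{Closed surfaces}

\begin{lemma}\label{lem:initial}
Let $\Gamma_t$, $t\ge0$, be one of the following: a smooth flow of closed surfaces on an interval $[0,T')$; the flow $\cB_{t-a^2}$ with $a>0$; or the flow $\sqrt t\,E_\sigma$ with $\Gamma_0=\cC_\sigma$. Let $\Sigma^i$ be closed surfaces with bounded entropy. Suppose that, outside a finite set $Z$, the set $\Gamma_0$ is smooth and $\Sigma^i\to\Gamma_0$ locally in $C^2$ with multiplicity one. Let $\mu^i$ start from $\Sigma^i$. Then $\mu^i_t\to\Gamma_t$, and singular points of $\mu^i$ cannot accumulate at $(x,0)$ if $x\notin Z$.
\end{lemma}

\begin{proof}
Near $x\notin Z$, each $\Sigma^i$ with $i$ large is empty or is a graph with small gradient. With the entropy bound, this gives $\int_{\Sigma^i}\Phi_{y,s}(\cdot,0)<1+\eta$ for all $y$ near $x$ and all small $s$, uniformly in $i$. By monotonicity and (F3), $\mu^i$ is regular with $|A|\le C/\sqrt t$ at positive times in a fixed neighborhood of $(x,0)$. This proves the second statement.

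Let $\mu$ be a subsequential limit. The entropy bound prevents mass from concentrating at $Z$, so $\mu_0=\Gamma_0$. Take $x\in\Gamma_0\setminus Z$. Each $\mu^i$ is initially a classical flow, by Corollary~\ref{cor:weak-strong}, and near $x$ its points move by at most $C\sqrt t$. With the curvature bound, this shows that $\mu_t\ne0$ for small $t>0$.

We have $\spt\mu_t\subset\Gamma_t$. In the first case this is Corollary~\ref{cor:weak-strong}. In the second case it holds for $t<a^2$ by scaling and Lemma~\ref{lem:barrier}(a) with arbitrary $\eps$. In the third case it is Proposition~\ref{prop:cone}. By (F1) the multiplicity is at most one. Lemma~\ref{lem:constancy} and Corollary~\ref{cor:eternal} now give $\mu_t=\Gamma_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:initial}]
Suppose that $\mu^i$ are counterexamples with $\delta_i\to0$. By Lemma~\ref{lem:initial} with $Z=\emptyset$, they converge to $\cB_{t-1}$, and their singular points can accumulate only at $(0,1)$. Theorem~\ref{thm:main}(a) gives a contradiction.
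\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Choose distinct points $p_1,\dots,p_k\in S_0$. In suitable orthonormal coordinates centered at $p_j$, the surface $S_0$ is locally a graph $z=\varphi_j(w)=O(|w|^2)$. Let $\chi\colon\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For small $\delta$, put $\chi_\delta(w)=\chi(\log|w|/\log\delta)$, and replace each of these graphs by the closure of
\[
z=(1-\chi_\delta)\varphi_j(w)+\chi_\delta\sqrt{\tfrac12|w|^2+\delta^6}\ \frac{\bar w^2}{|w|^2},\qquad w\ne0.
\]
The resulting surface $\Sigma^\delta$ agrees with $S_0$ for $|w|\ge\delta$ and with $\delta^3M$ for $|w|\le\delta^2$. It is embedded and diffeomorphic to $S_0\,\#\,k\,\mathbb{RP}^2$. The transition regions are graphs with uniformly bounded gradient, so the entropy is bounded independently of $\delta$.

We have $|w|^n|\nabla^n\chi_\delta|\le C_n/|\log\delta|$ for $n\ge1$. Let $\delta_i\to0$ and $\delta_i^3\le r_i\to0$. After passing to a subsequence, $\delta_i^3/r_i\to a\in[0,1]$, and in the coordinates at $p_j$,
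\begin{equation}\label{eq:limits}
r_i^{-1}\Sigma^{\delta_i}\to
\begin{cases}
aM\ \text{ smoothly}&\text{if }a>0,\\
\cC_\sigma\ \text{ smoothly away from }0&\text{if }a=0,
\end{cases}
\end{equation}
where $\sigma=\lim\chi_{\delta_i}(r_i)/\sqrt2$.

We claim that for small $\delta$, every flow starting sufficiently $C^2$-close to $\Sigma^\delta$ has the stated singular set and lies in $\mathcal V$ at time $T$. If not, there are $\delta_i\to0$ and counterexamples $\mu^i$. We choose their initial surfaces so close to $\Sigma^{\delta_i}$ that they too have bounded entropy, converge to $S_0$ away from the $p_j$, and satisfy \eqref{eq:limits} in $C^2$.

The flow $S_t$ extends slightly beyond $T$. By Lemma~\ref{lem:initial}, $\mu^i_t\to S_t$. So $\mu^i_T\in\mathcal V$ for large $i$, and the singular points with $t\le T$ accumulate only at the points $(p_j,0)$. By the same lemma, the dilations of $\mu^i$ by $\delta_i^{-3}$ about $(p_j,0)$ converge to $\cB_{t-1}$. Theorem~\ref{thm:main}(a) then gives a M\"obius singularity $X_{i,j}$ for each $j$.

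Hence $\mu^i$ must have a further singular point $(y_i,t_i)$, and we may assume that it tends to $(p_j,0)$. Dilate about $(p_j,0)$ by $r_i^{-1}$, where
\[
r_i=\max\left(\delta_i^3,\ |y_i-p_j|,\ \sqrt{t_i}\right).
\]
Along a subsequence, the dilated singular points converge to some $(y,t)$, and Lemma~\ref{lem:initial} applies by \eqref{eq:limits}. If $a=0$, the limit flow is $\sqrt t\,E_\sigma$, so singular points can accumulate only at $(0,0)$. But $\max(|y|,\sqrt t)=1$ in this case. If $a>0$, the limit flow is $\cB_{t-a^2}$, so $(y,t)=(0,a^2)$. The dilated points $X_{i,j}$ have the same limit, which contradicts Theorem~\ref{thm:main}(a).

This proves the claim. Existence of the flow is (F4). Uniqueness follows from Corollary~\ref{cor:weak-strong} and Proposition~\ref{prop:unique}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:round}]
Let $S_t$ be a round sphere, which has $|A|^2=\frac12|\h|^2$ and entropy $4/e$. Choose $\mathcal V$ so that its members have $|A|^2<\frac23|\h|^2$ and entropy less than $2$. By Andrews--Baker \cite{AB10}, a closed surface with this pinching flows smoothly to a round point. It stays embedded, since a double point would have density at least $2$. By Corollary~\ref{cor:weak-strong} and \eqref{eq:sphere}, this is the only continuation after time $T$.
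\end{proof}

\begin{cor}\label{cor:entropy}
For each $\Lambda$ there is $\delta>0$ as follows. Let $\Sigma$ have entropy at most $\Lambda$ and agree in $B_{1/\delta}$ with a normal graph over $M$ of $C^2$ norm at most $\delta$. If $\Sigma$ is closed, or agrees with $M$ outside some compact set, then $\lambda(\Sigma)\ge\lambda(M)$.
\end{cor}

\begin{proof}
If $\Sigma$ is closed, Theorem~\ref{thm:initial} and monotonicity give $\int_\Sigma\Phi_{y,s}(\cdot,0)\ge\lambda(M)$ for some $(y,s)$ within $\frac14$ of $(0,1)$. In the other case, note that dilations of the surfaces in the proof of Theorem~\ref{thm:closed} agree with $M$ on arbitrarily large balls. Use their outer parts to close up $\Sigma$ beyond radius $R$. This raises the entropy by at most a fixed constant. Apply the closed case and let $R\to\infty$.
\end{proof}

\subsection{Additional remarks}

\begin{remark}
Both $M$ and $\cC$ are Lagrangian. The expander $E$ is not, since its tangent plane at the origin is a complex line. So the flow $\cB$ stops being Lagrangian at the singular time. The Lagrangian Brakke flows that resolve a single Schoen--Wolfson cone in \cite{LW09} do not cover the $(2,1)$-cone. Proposition~\ref{prop:cone} shows that no integral Brakke flow of finite entropy resolves this cone through Lagrangians.
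\end{remark}

\begin{remark}
By Theorem~\ref{thm:closed}, any list of the generic singularities of closed surfaces in $\R^N$, $N\ge4$, must contain the M\"obius shrinker. We do not know whether the sphere, the cylinder and the M\"obius shrinker form a complete list of the non-flat embedded stable models.
\end{remark}

\begin{thebibliography}{CDHS}

\bibitem[AA81]{AA81} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).

\bibitem[AS96]{AS96} L. Ambrosio and H. M. Soner, \emph{Level set approach to mean curvature flow in arbitrary codimension}, J. Differential Geom. 43 (1996).

\bibitem[AB10]{AB10} B. Andrews and C. Baker, \emph{Mean curvature flow of pinched submanifolds to spheres}, J. Differential Geom. 85 (2010).

\bibitem[BLZ]{BLZ} K. Braxton, T.-K. Lee and J. J. Zhu, \emph{A stable self-shrinking M\"obius bundle in $\R^4$}, arXiv:2609.19648.

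\bibitem[CLSZ]{CLSZ} J. Chen, T.-K. Lee, A. Sun and X. Zhao, \emph{Closed mean curvature flows with prescribed tangent flows}, arXiv:2607.23879.

\bibitem[CDHS]{CDHS} O. Chodosh, J. M. Daniels-Holgate and F. Schulze, \emph{Mean curvature flow from conical singularities}, arXiv:2312.00759.

\bibitem[CS21]{CS21} O. Chodosh and F. Schulze, \emph{Uniqueness of asymptotically conical tangent flows}, Duke Math. J. 170 (2021).

\bibitem[CM12]{CM12} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I: generic singularities}, Ann. of Math. 175 (2012).

\bibitem[Ec04]{Ec04} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem[Hu90]{Hu90} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem[Il94]{Il94} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).

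\bibitem[KO26]{KO26} D. Kim and T. Ozuch, \emph{Blowdowns along Ricci flow in dimension four}, arXiv:2611.00139.

\bibitem[LL26]{LL26} T.-K. Lee and Y.-I. Lee, \emph{Stability of Lagrangian shrinking surfaces}, arXiv:2612.09721.

\bibitem[LZ24a]{LZ-tangent} T.-K. Lee and X. Zhao, \emph{Uniqueness of conical singularities for mean curvature flows}, J. Funct. Anal. 286 (2024).

\bibitem[LZ24b]{LZ-closed} T.-K. Lee and X. Zhao, \emph{Closed mean curvature flows with asymptotically conical singularities}, preprint, 2024.

\bibitem[LW09]{LW09} Y.-I. Lee and M.-T. Wang, \emph{Hamiltonian stationary shrinkers and expanders for Lagrangian mean curvature flows}, J. Differential Geom. 83 (2009).

\bibitem[NO25]{NO25} K. Naff and T. Ozuch, \emph{Linear stability of the blowdown Ricci shrinker in 4D}, arXiv:2509.05470.

\bibitem[SW20]{SW20} F. Schulze and B. White, \emph{A local regularity theorem for mean curvature flow with triple edges}, J. Reine Angew. Math. 758 (2020).

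\bibitem[Sh26]{Shin} H. Shin, \emph{Open full-metric formation and local marked first-order asymptotic moduli of FIK blowdown singularities}, arXiv:2608.08533.

\bibitem[Wh05]{Wh05} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

\bibitem[Wh09]{Wh09} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009).

\end{thebibliography}

\end{document}
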